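# On the complexity of 0-1 programs that are solved by one lifted cover inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Computing a prescribed sequentially lifted cover inequality is NP-hard, but this does not tell whether the programs that such inequalities solve are themselves hard. We show that they are at least as hard as approximating worst-case lattice problems within a polynomial factor. This holds even when a single lifted cover inequality of an aggregated row suffices and all its lifting coefficients are 0 or 1. We prove the same kind of hardness for a single 0-1 knapsack equation of Chvátal rank one. Under the standard lattice assumption, it follows that integer programming over polytopes of Chvátal rank one has no polynomial time algorithm, and that the cutting planes proof system is not weakly automatable.

## 1 Introduction

Sequentially lifted cover inequalities (LCIs) are among the basic cutting planes of 0-1 programming. Zemel [26] showed that they can be computed in polynomial time if only up-lifting is used, and Chen and Dai [10] showed that computing them is NP-hard in general. It is also NP-hard to separate LCIs [17], to separate Chvátal–Gomory (CG) cuts [13], and to find short cutting plane proofs [16].

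All these hardness results concern the production of cuts of a prescribed form. They leave room for an algorithm that obtains the effect of the cuts by other means. Such shortcuts do exist: extended formulations approximate the knapsack cover inequalities [6] and the CG closure of packing problems [14]. This leads to the following question.

> If a 0-1 program can be solved by a few easily verified cutting planes, can it be solved in polynomial time by any method at all?

Two forms of this question are known as open problems.

The first goes back to Boyd and Pulleyblank [9], who observed that integer feasibility over polytopes of Chvátal rank one lies in NP ∩ coNP. Whether it can be decided in polynomial time was studied and left open by Cornuéjols, Lee, and Li [12].

The second asks whether the cutting planes proof system is *weakly automatable* [4], that is, whether formulas with short refutations can be distinguished from satisfiable ones in polynomial time. For much stronger systems, cryptographic assumptions give a negative answer [19, 8, 3]. Those proofs rule out feasible interpolation, so they cannot apply to cutting planes, which has this property [24]. For cutting planes, a positive answer was known to put parity games in P [7].

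We give a negative answer to both forms, assuming that the closest and shortest vector problems cannot be approximated within polynomial factors in randomized polynomial time. This is the usual worst-case assumption of lattice cryptography [25]. Some assumption is needed, since both answers are positive if P = NP. Moreover, neither problem can be NP-hard unless NP = coNP. Our results are as follows.

- It is hard to distinguish feasible 0-1 programs from those refuted by **one** up-lifted cover inequality of an aggregated row (Theorem 1). Without lifting, this problem is polynomial (Observation 1).
- Cutting planes is not weakly automatable, even if proofs are tree-like and have polynomially bounded coefficients (Corollary 2).
- It is hard to solve **one** 0-1 knapsack equation whose relaxation is promised to have Chvátal rank at most one (Theorem 2).

The lattice tools are classical. Dual vectors were used to certify distance from a lattice in [20, 18], and they serve as secret keys in [2, 25]. Knapsack equations with a hidden thin direction were studied in [1], and the effect of reduced bases on branching in [22]. The random perturbation in Theorem 2 comes from [15, 23]. Our contribution is to turn these certificates into the restricted cuts listed above.

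Section 2 gives a condition under which one LCI solves a program. Section 3 collects the facts on lattices. The two theorems are proved in Sections 4 and 5.

## 2 Solving a 0-1 program by one lifted cover inequality

For $A\in\mathbb Z^{m\times N}$ and $b\in\mathbb Z^m$, consider the program and its relaxation
$$Ax=b,\quad x\in\{0,1\}^N,\qquad\qquad P=\{x\in[0,1]^N: Ax=b\}. \tag{1}$$
If $\pi$ is integral and $\pi^Tx\le c$ holds on $P$, then $\pi^Tx\le\lfloor c\rfloor$ is a *CG cut*. The points of $P$ that satisfy all CG cuts form the *Chvátal closure* $P'$. The polytope has *rank at most one* if $P'=\operatorname{conv}(P\cap\mathbb Z^N)$.

For $\lambda\in\mathbb Q^m$, we call $\lambda^TAx\le\lambda^Tb$ an *aggregated row*. Put $\tilde x_j=1-x_j$ if $x_j$ has a negative coefficient in this row, and $\tilde x_j=x_j$ otherwise. After scaling, the row defines a knapsack set
$$X=\{\tilde x\in\{0,1\}^N: a^T\tilde x\le a_0\},\qquad a\in\mathbb Z^N_+ .$$
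A *cover* is a set $C$ with $\sum_{j\in C}a_j>a_0$, and its *cover inequality* is $\sum_{j\in C}\tilde x_j\le|C|-1$. Starting from a minimal cover, *up-lifting* treats the other variables one at a time. If $J$ is the set already treated, the next variable receives the coefficient
$$\alpha_j=|C|-1-\max\Big\{\sum_{i\in C}\tilde x_i+\sum_{i\in J}\alpha_i\tilde x_i:\ \tilde x\in X,\ \tilde x_j=1\Big\}. \tag{2}$$
We call the result an *up-lifted* LCI. These are the non-project LCIs of [10].

A cut *refutes* (1) if no point of $P$ satisfies it. For unlifted covers, such a refutation is easy to replace.

**Observation 1.** *Feasible programs can be distinguished in polynomial time from programs refuted by a cover inequality of an aggregated row.*

*Proof.* For every $j$ and every $c\in\{0,1\}$ with $P\cap\{x_j=c\}=\varnothing$, add the equation $x_j=1-c$. This preserves all 0-1 solutions. Suppose that the cover inequality of $C$ refutes (1). Then no point of $P$ has $\tilde x_j=0$ with $j\in C$, so we add $\tilde x_j=1$ for all $j\in C$. These equations contradict the aggregated row, and the resulting linear program is infeasible. ∎

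For $s\in\mathbb R$, let $\langle s\rangle$ be its distance to the nearest integer. For a vector $v$, let $\langle v\rangle=\sum_j\langle v_j\rangle$. We call (1) *thin* if some $\lambda\in\mathbb Q^m$ satisfies
$$\langle A^T\lambda\rangle\le\tfrac1{16},\qquad \langle\lambda^Tb\rangle\ge\tfrac14. \tag{3}$$

**Lemma 1.** *Suppose that (1) is thin, that $P\neq\varnothing$, and that every column of $A$ has $\ell_1$-norm at most 3. Then (1) is refuted by an inequality with coefficients in $\{0,\pm1\}$ that is both a CG cut and an up-lifted LCI of an aggregated row.*

*Proof.* Subtracting integers from the entries of $\lambda$ preserves (3), so assume $|\lambda_i|\le1/2$. Write
$$A^T\lambda=\pi+\varphi,\quad \pi\in\mathbb Z^N,\quad \|\varphi\|_1\le\tfrac1{16},\qquad \beta=\lambda^Tb. \tag{4}$$
Since $|\pi_j|\le 3/2+1/16$, we have $\pi\in\{0,\pm1\}^N$. The fractional part of $\beta$ lies in $[1/4,3/4]$, and $|\pi^Tx-\beta|\le1/16$ on $P$. Hence
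$$\lfloor\beta\rfloor<\pi^Tx<\lfloor\beta\rfloor+1\qquad\text{for all }x\in P. \tag{5}$$
Thus $\pi^Tx\le\lfloor\beta\rfloor$ is a CG cut that refutes (1). By (4), it has the same 0-1 solutions as the aggregated row $(\pi+\varphi)^Tx\le\beta$.

Let $E$ be the support of $\pi$. In complemented variables, the cut reads $\sum_{j\in E}\tilde x_j\le k$, and $X$ is its set of 0-1 solutions. Since $P\ne\varnothing$, (5) gives $0\le k<|E|$. Replacing $\lambda$ by $-\lambda$ replaces $k$ by $|E|-1-k$. We may therefore assume that $k\ge1$ or $|E|=1$.

Any $C\subseteq E$ with $|C|=k+1$ is a minimal cover. By induction along any lifting sequence, the maximum in (2) equals $k-1$ for $j\in E\setminus C$ and equals $k$ for $j\notin E$. The lifting coefficients are 1 and 0, respectively, so the LCI is our cut. ∎

The condition on the columns can be met by the standard encoding of sums with binary adders.

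**Lemma 2.** *From (1) one can construct in polynomial time a 0-1 program $\hat A\hat x=\hat b$ such that:*

1. *every equation has one of the forms $p=0$, $p=1$, $p=q$, or $p+q=\sigma+2\kappa$, where the letters denote distinct variables;*
2. *every column of $\hat A$ has $\ell_1$-norm at most 3;*
3. *the new program is feasible if and only if (1) is, and it is thin if (1) is.*

*Proof.* Introduce a variable $x_0$ with the equation $x_0=1$, and replace $b$ by $bx_0$. Move negative terms to the other side, and expand all coefficients in binary. Each original equation now equates two sums of terms $2^kx_j$. Give every term its own copy of $x_j$, and link the copies by a chain $x_j=x_j^{(1)}$, $x_j^{(1)}=x_j^{(2)}$, and so on.

Process each sum in increasing order of the weights $2^k$. While it contains two terms $2^kp$ and $2^kq$, replace them by $2^k\sigma+2^{k+1}\kappa$, where $\sigma$ and $\kappa$ are new variables, and add the equation $p+q=\sigma+2\kappa$. The number $T$ of terms stays constant, and every processed weight keeps one term. Hence there are at most $T^2$ replacements. Afterwards each side has at most one term of each weight. Equate the two sides weight by weight, reading a missing term as zero.

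A copy occurs in at most two chain equations and in one other equation. A new variable has coefficient 1 or 2 in its defining equation and coefficient 1 in one later equation. This proves the first two claims.

Every 0-1 solution of (1) extends to the new program, by uniqueness of binary expansions. Conversely, every original equation is a linear combination of the new ones. That is, $(A\ \ 0)=U\hat A$ and $b=U\hat b$ for a rational matrix $U$. So feasibility is preserved in both directions. If $\lambda$ satisfies (3), then $U^T\lambda$ satisfies (3) for the new program. ∎

## 3 The dual vector by Håstad (1988)

Let $B\in\mathbb Z^{n\times n}$ be nonsingular and let $L=B\mathbb Z^n$. The dual lattice is $L^*=\{w: B^Tw\in\mathbb Z^n\}$. We write $\|\cdot\|$ for the Euclidean norm and $\operatorname{sv}(L)$ for the length of a shortest nonzero vector of $L$. For a function $\gamma=\gamma(n)\ge 1$, consider the following promise problems.

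> **Problem GapCVP$_\gamma$.** Given $B$, $t\in\mathbb Z^n$, and a positive integer $d$, distinguish $\operatorname{dist}(t,L)\le d$ from $\operatorname{dist}(t,L)>\gamma d$.

> **Problem GapSVP$_\gamma$.** Given $B$ and a positive integer $d$, distinguish $\operatorname{sv}(L)\le d$ from $\operatorname{sv}(L)>\gamma d$.

We use two published results.

**Lemma 3 (Håstad [18]).** *For every $t\notin L$ there is a nonzero $w\in L^*$ with*
$$\frac{\langle w^Tt\rangle}{\|w\|}\ \ge\ \frac{\operatorname{dist}(t,L)}{6n^2+1}.$$

**Lemma 4 (Banaszczyk [5]).** *The lattice $L^*$ contains $n$ linearly independent vectors of length at most $n/\operatorname{sv}(L)$. Every point of $\mathbb R^n$ is within distance $n/\operatorname{sv}(L)$ of $L^*$.*

In Lemma 3, put $\delta=\langle w^Tt\rangle$ and multiply $w$ by $\lfloor1/(2\delta)\rfloor$. Since $\lfloor1/(2\delta)\rfloor\delta\in[1/4,1/2]$, we obtain the following.

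**Observation 2.** *For every $t\notin L$ there is $w\in L^*$ with $\langle w^Tt\rangle\ge1/4$ and $\|w\|\le4n^2/\operatorname{dist}(t,L)$.*

Both reductions use the same 0-1 program. Given positive integers $\ell,r$ and a vector $s\in\mathbb Z^n$, put $R=2^{r-1}$ and define the affine functions
$$z_i=\sum_{k=0}^{\ell-1}2^ku_{ik}-s_i,\qquad e_i=\sum_{k=0}^{r-1}2^kv_{ik}-R,\qquad i=1,\dots,n.$$
The program has the $N=n(\ell+r)$ binary variables $x=(u,v)$ and the $n$ equations
$$Bz-e=t. \tag{6}$$
We call each of the $2n$ sums $z_i+s_i$ and $e_i+R$ a *register*.

## 4 Hardness of programs solved by one lifted cover inequality

A lattice point close to $t$ gives a solution of (6). If $t$ is far from the lattice, Håstad's vector gives multipliers for an aggregated row. The reduction does not have to know this vector.

**Theorem 1.** *Let $\gamma=300n^{5/2}$. There is a deterministic polynomial time map from instances of* GapCVP$_\gamma$ *to 0-1 programs with the following properties.*

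1. *If $\operatorname{dist}(t,L)\le d$, the program is feasible.*
2. *If $\operatorname{dist}(t,L)>\gamma d$, the program is thin. Either its relaxation is empty, or it is refuted by one up-lifted LCI of an aggregated row. This LCI has coefficients in $\{0,\pm1\}$ and is a CG cut.*

*The program has at most four nonzero coefficients per row and three per column, all in $\{\pm1,\pm2\}$.*

*Proof.* Let $R$ be the power of two with $d<R\le2d$. By Cramer's rule, we can compute a polynomially bounded $\ell$ such that $\|Bz-t\|\le d$ implies $\|z\|_\infty<2^{\ell-1}$. Set $s_i=2^{\ell-1}$ for all $i$, form (6), and apply Lemma 2.

If $\operatorname{dist}(t,L)\le d$, a closest lattice point $Bz$ and its error $e=Bz-t$ fit into the registers. Hence the program is feasible.

Suppose that $\operatorname{dist}(t,L)>\gamma d$. Written in the form (1), the system (6) has right-hand side $t'=t+Bs-R\mathbf 1$. Since $Bs\in L$,
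$$\operatorname{dist}(t',L)>300n^{5/2}d-2\sqrt n\,d\ \ge\ 256n^{5/2}d .$$
Observation 2 gives a rational vector $w\in L^*$ with $\langle w^Tt'\rangle\ge1/4$ and $\|w\|\le1/(64\sqrt n\,d)$.

Take $\lambda=w$. In the aggregated row, the coefficient of $u_{ik}$ is the integer $2^k(B^Tw)_i$. The coefficient of $v_{ik}$ is $-2^kw_i$, and
$$\sum_{i=1}^n\sum_{k=0}^{r-1}2^k|w_i|\le2R\|w\|_1\le4d\sqrt n\,\|w\|\le\tfrac1{16}.$$
Thus (6) is thin, and Lemmas 2 and 1 complete the proof. ∎

The cut in Theorem 1 makes $P'$ empty. By (5), branching on the disjunction $\pi^Tx\le\lfloor\beta\rfloor$ or $\pi^Tx\ge\lfloor\beta\rfloor+1$ leaves two infeasible linear programs. This gives the following consequence.

**Corollary 1.** *Unless* GapCVP$_{300n^{5/2}}$ *is in* P, *no polynomial time algorithm distinguishes feasible 0-1 programs from those refuted by one up-lifted LCI of an aggregated row. The same holds for one CG cut and for one branching on a disjunction with coefficients in $\{0,\pm1\}$. In particular, there is no way to assign to each program a set between $P\cap\mathbb Z^N$ and $P'$ whose emptiness is decidable in polynomial time.*

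We next turn to formulas in conjunctive normal form. A *cutting planes refutation* starts from the inequalities of the clauses and the bounds $0\le x_j\le1$. It derives $0\le-1$ by addition, multiplication by positive integers, and division with rounding. It is *tree-like* if every derived line is used at most once. A proof system is weakly automatable if some polynomial time algorithm, given a formula and a number $S$ in unary, accepts whenever the formula has a refutation of size at most $S$ and rejects whenever it is satisfiable.

**Corollary 2.** *If tree-like cutting planes with polynomially bounded coefficients is weakly automatable, then* GapCVP$_{300n^{5/2}}$ *is in* P. *The same conclusion holds for every proof system that polynomially simulates it.*

*Proof.* Let $Ax=b$ be the program of Theorem 1, with $m$ equations and $N$ variables. Replace each equation by the clauses that exclude its violating assignments. If $\operatorname{dist}(t,L)\le d$, the formula is satisfiable. It suffices to give a refutation of polynomial size when the program is thin.

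By completeness of cutting planes [11], both inequalities of an equation can be derived from its clauses. There are only four forms of equations, so these derivations can be taken tree-like and of constant size.

Take $\lambda,\pi,\varphi,\beta$ as in (4). Put $Q=24m$, and let $\mu_i$ be an integer nearest to $Q\lambda_i$. Every component of $Ax-b$ has absolute value at most 3 on the unit cube. Hence the integral affine function
$$H(x)=\mu^T(Ax-b)-Q\pi^Tx$$
satisfies, on the cube,
$$|H(x)+Q\beta|\le Q|\varphi^Tx|+\tfrac{3m}{2}\le \tfrac Q8 .$$
Let $h$ be the minimum of $H$ on the cube. The inequality $-H(x)\le-h$ is a nonnegative integer combination of the bounds. Adding $\mu^T(Ax-b)\le0$ gives $Q\pi^Tx\le-h$, where $-h\le Q(\beta+1/8)$. Division by $Q$ yields $\pi^Tx\le\lfloor\beta\rfloor$.

The same derivation with opposite signs yields $-\pi^Tx\le-\lfloor\beta\rfloor-1$. The sum of the two inequalities is $0\le-1$. This refutation is tree-like, has $O(m+N)$ lines, and uses only polynomially bounded integers. ∎

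## 5 Hardness of knapsack equations of Chvátal rank one

Theorem 1 does not yet settle the problem of [9, 12], because its feasible programs may have large rank. We now construct a single knapsack equation whose Chvátal closure consists of one integer point.

The difficulty is that fixing the value of a register by cuts does not fix its bits in the relaxation. We therefore use a separate pair of cuts for each bit. A random offset ensures that all these cuts have rank one.

**Theorem 2.** *Suppose that a polynomial time algorithm decides whether*
$$P=\{x\in[0,1]^N: a^Tx=a_0\},\qquad a\in\mathbb Z_+^N,\quad a_0\in\mathbb Z,$$
*contains an integer point, under the promise that $P$ has Chvátal rank at most one. Then* GapSVP$_{cn^4}$ *has a randomized polynomial time algorithm, for an absolute constant $c$. This holds even under the stronger promise that $P'$ is empty or is a single integer point.*

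*Proof.* Complementing variables preserves the promise, so we may allow coefficients of either sign. Let $(B,d)$ be an instance of GapSVP$_\gamma$ with $\gamma=cn^4$. Call it *short* if $\operatorname{sv}(L)\le d$ and *long* if $\operatorname{sv}(L)>\gamma d$.

**Step 1. Normalizing the lattice**

Apply the LLL algorithm [21] to $B$. If the first basis vector has length at most $\gamma d$, answer "short". Otherwise $B=\tilde BU$, where the columns of $\tilde B$ are orthogonal and have length at least $2^{-n/2}d$. The matrix $U$ is unit upper triangular, with off-diagonal entries of absolute value at most $1/2$. The entries of $U^{-1}$ are at most $(3/2)^n$ in absolute value. Therefore
$$\|z\|_\infty\le n(3/2)^n2^{n/2}\,\|Bz\|/d\le2^{3n}\|Bz\|/d\qquad\text{for all }z\in\mathbb R^n.$$

Round the entries of $2^{6n}B/d$ to the nearest integers, obtaining $\hat B$. Then
$$\big\|\hat Bz-2^{6n}Bz/d\big\|\le\tfrac12n^{3/2}\|z\|_\infty\le\tfrac12\big\|2^{6n}Bz/d\big\|.$$
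Replace $B$ by $\hat B$ and $d$ by $2^{6n+1}$. From now on,
$$\|z\|_\infty\le\|Bz\|\qquad\text{for all }z\in\mathbb R^n. \tag{7}$$
A short instance has $\operatorname{sv}(L)\le d$, and a long instance has $\operatorname{sv}(L)>\gamma d/4$.

**Step 2. Constructing the equation**

Let $R=2^{r-1}$ be the least power of two that is at least $2\sqrt n\,d$. Let $\ell$ be the least integer with $2^{\ell-2}\ge4nR$. Then $N=n(\ell+r)=O(n^2)$.

Choose $e^*$ uniformly from $\mathcal E=\{-R,\dots,R-1\}^n$. Let $t$ be the unique point of $B[0,1)^n$ with $t+e^*\in L$. The point $t$ is integral and depends only on the coset $e^*+L$. Put $z^*=B^{-1}(t+e^*)$. By (7),
$$\|z^*\|_\infty\le1+R\sqrt n<2^{\ell-2}.$$

Independently, choose each $s_i$ uniformly from $2^{\ell-2}+\{0,\dots,2^{\ell-1}-1\}$. Then $z^*$ and $e^*$ fit into the registers and define a 0-1 solution $x^*$ of (6). For a register with $p$ bits, its value at $x^*$ is uniformly distributed modulo $2^{p-1}$.

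Define
$$g(x)=Bz-e-t=B(z-z^*)-(e-e^*).$$
Compute a positive integer $M$, of polynomial encoding length, that bounds $\|g(x)\|_1$ on the unit cube. Put $\eta=1/(40N)$ and $Q=80NM$. Our knapsack equation is
$$\sum_{i=1}^nQ^{i-1}g_i(x)=0. \tag{8}$$
Let $P$ be its relaxation. Note that (8) is determined by $B$, $t$, and $s$.

In Steps 3 and 4 we show that, for a long instance, $P'=\{x^*\}$ with probability at least $9/10$.

**Step 3. Determining the bits**

Call an affine function $F$ *locked* if its coefficients and constant term are integers and, for some $\lambda\in\mathbb R^n$,
$$|F(x)-\lambda^Tg(x)|\le1-\eta\qquad\text{for all }x\in[0,1]^N. \tag{9}$$
Assume that the instance is long. For every vector $\varepsilon$ with $\|\varepsilon\|\le n/\operatorname{sv}(L)$, and every point of the cube,
$$|\varepsilon^T(e-e^*)|\le\frac{2R\,n^{3/2}}{\operatorname{sv}(L)}\le\frac{32n^2}{\gamma}\le\eta. \tag{10}$$
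Here we used $R\le4\sqrt n\,d$. The last inequality holds for a sufficiently large absolute constant $c$, because $N=O(n^2)$. We construct two families of locked functions.

(a) Let $w_1,\dots,w_n\in L^*$ be the independent vectors of Lemma 4. The functions $F_i=w_i^TB(z-z^*)$ are integral, and $F_i-w_i^Tg=w_i^T(e-e^*)$. By (10), they are locked.

(b) Consider a register $y=\sum_{k=0}^{p-1}2^kx_k$ and an index $1\le j\le p-1$. Split
$$2^{-j}y=h_j+\psi_j,\qquad h_j=\sum_{k\ge j}2^{k-j}x_k,\qquad\psi_j=\sum_{k<j}2^{k-j}x_k .$$
A star will denote the value at $x^*$. The difference $y-y^*$ is a coordinate either of $z-z^*$ or of $B(z-z^*)-g$. Hence there are real vectors $\xi,\nu$ with
$$2^{-j}(y-y^*)=\xi^TB(z-z^*)+\nu^Tg .$$
By Lemma 4, write $\xi=w+\varepsilon$ with $w\in L^*$ and $\|\varepsilon\|\le n/\operatorname{sv}(L)$. The function
$$F=h_j-h_j^*-w^TB(z-z^*)$$
is integral, and substitution gives
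$$F-(\varepsilon+\nu)^Tg=\varepsilon^T(e-e^*)+\psi_j^*-\psi_j .$$
On the cube, $0\le\psi_j\le1-2^{-j}$. By (10), $F$ is therefore locked whenever
$$2\eta-2^{-j}\le\psi_j^*\le1-2\eta. \tag{11}$$
The integer $2^j\psi_j^*$ is uniform in $\{0,\dots,2^j-1\}$. Each inequality in (11) fails for at most $2\eta2^j$ of these values. There are fewer than $N$ pairs of a register and an index. Hence all functions in (b) are locked with probability at least $1-4\eta N=9/10$.

Together with $g$, these functions determine $x^*$. Indeed, suppose that they all vanish at a real point $x$. Family (a) gives $z=z^*$, and then $g=0$ gives $e=e^*$. Thus $y=y^*$ for every register, and family (b) gives $h_j=h_j^*$ for all $j$. With $h_0=y$ and $h_p=0$, the bits are $x_j=h_j-2h_{j+1}$. So $x=x^*$.

**Step 4. Obtaining the cuts from the single equation**

If an integral affine function has absolute value less than 1 on $P$, two CG cuts force it to vanish on $P'$. We apply this fact twice.

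First, let $G_k=\sum_{i\ge k}Q^{i-k}g_i$. By (8), on $P$ we have
$$|G_k|=\Big|\sum_{i<k}Q^{i-k}g_i\Big|\le M/Q<1 .$$
Hence every $G_k$ vanishes on $P'$. Since $g_k=G_k-QG_{k+1}$, with $G_{n+1}=0$, we get $g=0$ on $P'$.

Second, let $F$ be locked, with multipliers $\lambda$. Put
$$m_i=\big\lfloor Q(\lambda_i-\lfloor\lambda_i\rfloor)\big\rfloor,\qquad\theta=\sum_{i=1}^nm_iQ^{-i}.$$
The fractional parts of $\theta Q^{i-1}$ and of $\lambda_i$ both lie in $[m_i/Q,(m_i+1)/Q)$. Therefore
$$\theta Q^{i-1}=\lambda_i+k_i+\delta_i,\qquad k_i\in\mathbb Z,\quad|\delta_i|<1/Q .$$
Multiplying (8) by $\theta$ gives $(\lambda+k+\delta)^Tg=0$ on $P$. By (9), on $P$ we have
$$|F+k^Tg|=|F-\lambda^Tg-\delta^Tg|\le1-\eta+M/Q<1 .$$
The function $F+k^Tg$ is integral, so it vanishes on $P'$. Since $g=0$ on $P'$, so does $F$.

All cuts used here are CG cuts of $P$ itself. Together with Step 3, this proves that $P'=\{x^*\}$ with probability at least $9/10$.

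**Step 5. Deciding the lattice problem**

Use the assumed algorithm to search for a solution of (8), fixing one variable at a time. Stop any call that exceeds its polynomial time bound. Answer "long" if the search returns a solution whose error vector is $e^*$, and answer "short" otherwise.

Suppose that the instance is long and $P'=\{x^*\}$. Fixing variables gives another knapsack equation, whose relaxation is a face of $P$. The closure of this face is contained in the intersection of the face with $P'$. It is therefore empty or the single integer point $x^*$. Every call satisfies the promise, and the search returns $x^*$. We answer "long" with probability at least $9/10$.

Suppose that the instance is short, and take $0\ne f\in L$ with $\|f\|\le d$. Every coset of $L$ that meets $\mathcal E$ contains a point $e\in\mathcal E$ with $e+f\notin\mathcal E$. The number of such cosets is therefore at most
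$$\|f\|_1(2R)^{n-1}\le\frac{\sqrt n\,d}{2R}\,|\mathcal E|\le\frac{|\mathcal E|}{4}.$$
For fixed $s$, the outcome of the search depends only on the coset of $e^*$, whether or not the promise holds. It recovers $e^*$ for at most one point of each coset. We answer "long" with probability at most $1/4$.

Thus the answer is correct with probability at least $3/4$ in both cases. ∎
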